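\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\Nr}{\mathrm{Nr}\,}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\id}[1]{\mathfrak{#1}}
\newcommand{\lle}{\preccurlyeq}

\title{Sub-Burgess and sub-Weyl bounds for $\GL_2\times\GL_1$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_2$ over a number field. For every Hecke character $\chi$ we bound $L(1/2,\pi\otimes\chi)$ by $\Cond(\chi)^{23/64+\epsilon}$, with explicit dependence on $\pi$. We also prove the bound $\Cond(\chi)^{1/3-\delta}P^{1/4}$, where $P$ is the largest norm of a prime at which $\chi$ ramifies. Thus the Weyl exponent is beaten for all characters without a large ramified prime. For smooth cube-free conductors the exponent is $30/91$.
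\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Exponents of Burgess and Weyl}

Amplification bounds a central value by placing it in a second moment weighted with a short Dirichlet polynomial. Duke, Friedlander and Iwaniec \cite{DFI} applied it to the twists $L(1/2,\pi\otimes\chi)$ of a fixed cusp form. Over $\mathbb Q$, Bykovski\u\i\ \cite{By} and Blomer \& Harcos \cite{BH08} then reached the Burgess exponent $3/8$. Over a number field, Wu \cite{Wu14} obtained $3/8+\vartheta/4$ by the method of Michel \& Venkatesh \cite{MV}, where $\vartheta$ is an exponent towards the Ramanujan conjecture. In \cite[Theorem 2.1]{Wu17} he made the dependence on $\pi$ explicit, with a bound of size at least
\begin{equation}\label{WuBd}
\Cond(\pi_\infty)^C\,\Cond(\pi_\fin)^{3/4}\,\Cond(\chi)^{3/8+\vartheta/4}.
\end{equation}
Yang \cite{Ya} removed $\vartheta$ and lowered the exponent of $\Cond(\pi_\fin)$, using a relative trace formula.

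The Weyl exponent $1/3$ is known for special characters. Over $\mathbb Q$ these include $|\cdot|^{it}$ \cite{Go}, quadratic characters when $\pi$ is self-dual \cite{CI}, characters modulo high powers of a prime \cite{BM}, and characters whose conductor has a suitable factor near its cube root \cite{LM}. Archimedean twists over imaginary quadratic fields are treated in \cite{GLQ}. A sub-Weyl bound in the $t$-aspect over $\mathbb Q$ was announced in \cite{HMSS}.

Our main result is Theorem \ref{Main}. For fixed $\pi$ it has the following consequence.

\begin{corollary}\label{Cor}
Let $P$ be the largest norm of a prime at which $\chi$ ramifies, with $P=1$ if there is none. There is an absolute constant $\delta>0$ such that, over every number field and for every unitary Hecke character $\chi$,
$$L(1/2,\pi\otimes\chi)\ll_{\pi,\epsilon}\min\left\{\Cond(\chi)^{\frac38-\frac1{64}+\epsilon},\ \Cond(\chi)^{\frac13-\delta}P^{\frac14}\right\}.$$
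\end{corollary}

The second bound is of sub-Weyl strength in the archimedean aspect, in the depth aspect, for smooth conductors, and for any mixture of these. The theorem also gives explicit exponents:
\begin{itemize}
\item[(1)] If $\chi_\infty$ is bounded, the conductor is cube-free and $P=\Cond(\chi)^{o(1)}$, the exponent is $30/91=1/3-1/273$.
\item[(2)] If $\chi$ ramifies at a prime of norm $\Cond(\chi)^u$, the exponent is at most $1/3$ for $2/3\le u\le16/21$. It is smaller than $1/3$ for $2/3<u<8/11$.
\end{itemize}

\subsection{Cancellation among Orbital Integrals}

We start from the amplified second moment of \cite{By,BH08,Ya}, in the adelic form of \cite{Ya}, with the test vectors of \cite{MV,Wu14}. The level $H$ of the family may be any divisor of the analytic conductor, in the spirit of \cite{BM,LM}. Over $\mathbb Q$ and for prime conductor $H$, the regular orbits contribute a sum of the shape
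$$\sum_{m-n=\ell}\beta(\ell)\,\alpha(m)\,\alpha'(n)\,K(m/\ell).$$
Here $\beta$ comes from the amplifier, $\alpha$ and $\alpha'$ are divisor functions, and $K$ is a hypergeometric sum modulo $H$. Taking absolute values gives the Burgess exponent.

We use a product of two amplifiers, so that $\ell=ad$ with independent coefficients $u(a)u'(d)$. For fixed $d$ the sum splits into bilinear forms with the small matrices
$$\mathbf M_x=\left(u(i-j)\,K\Big(\frac{x+i}{i-j}\Big)\right)_{i,j},\qquad x=m/d .$$
They depend on $m$ and $d$ through the single parameter $x$. By positivity we complete the sum over $x$, and then estimate the average trace of $(\mathbf M_x\mathbf M_x^*)^k$. The choice $k=3$ beats the Burgess exponent, and $k\ge4$ beats the Weyl exponent.

Completing a variable by H\"older's inequality goes back to Burgess \cite{Bu}; see \cite{FKMS} for trace functions. Traces of higher powers have been used for other bilinear forms in \cite{GM,BP}. The count of relations between square roots in \S\ref{Tri} is a simple relative of the first spacing problem of Bombieri \& Iwaniec \cite{BI}.

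We do not reach the Weyl exponent for prime conductors. It would follow from Proposition \ref{Key} with $k=3$, $D=1$ and $A=H^{2/3}$ if the term $\eta$ could be dropped, and this requires cancellation beyond Deligne's bound. The constant $\delta$ is very small, and we have not computed it.

\subsection{Plan of the Paper}

In \S2 we state the theorem and derive it from lemmas proved later. The local computations are in \S3. In \S4 we estimate the terms for which no cancellation between regular orbits is needed. That cancellation is obtained in \S5. The Appendix gives the lower bound for the amplifier.

\section{Main Result and First Reductions}

\subsection{Notation and Statement}

Let $F$ be a number field with ring of integers $\id o$ and adele ring $\A$. Absolute values are normalized, so $|\cdot|_v$ is the square of the modulus at a complex place. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A)$ with central character $\omega$, and let $\chi$ be a unitary Hecke character. We write $\Cond(\cdot)$ for analytic conductors.

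\begin{theorem}\label{Main}
There are absolute constants $C,\delta>0$ such that the following bounds hold, with implied constants depending only on $F$ and $\epsilon>0$.
\begin{itemize}
\item[(1)] For all $\pi$ and $\chi$,
$$L(1/2,\pi\otimes\chi)\ll\Cond(\pi_\infty)^C\,\Cond(\pi_\fin)^{\frac58+\epsilon}\,\Cond(\chi)^{\frac{23}{64}+\epsilon}.$$
\item[(2)] For all $\pi$ and $\chi$, with $P$ as in Corollary \ref{Cor},
$$L(1/2,\pi\otimes\chi)\ll\Cond(\pi)^C\,\Cond(\chi)^{\frac13-\delta}P^{\frac14}.$$
\item[(3)] Suppose that the conductor of $\chi$ is $\id h\id h'$, where $\id h$ is cube-free, prime to $\id h'$, and of norm $H\ge\Cond(\chi)^{2/3}$. Then for $k=3,4,5$,
$$L(1/2,\pi\otimes\chi)\ll\Cond(\pi)^C\,\Cond(\chi)^\epsilon\left(H^{\frac12-\frac1{8(k-1)}}+\Cond(\chi)^{\frac13}\Big(\frac{\Cond(\chi)^{2/3}}H\Big)^{\frac{k-3}{4k}}\right).$$
\end{itemize}
\end{theorem}

Part (1) improves both numerical exponents in \eqref{WuBd}. The exponent $30/91$ comes from (3) with $k=5$ and $H=\Cond(\chi)^{64/91+o(1)}$. The two ranges of $u$ in the introduction come from $k=3$ and $k=4$.

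We use the following notation.
\begin{itemize}
\item $p_v$ is the cardinality of the residue field if $v<\infty$, and $p_v=2$ if $v\mid\infty$.
\item $Q_v=\Cond(\chi_v)$ for $v<\infty$. For $v\mid\infty$, a number $Q_v\ge1$ with $Q_v\asymp\Cond(\chi_v)$ is specified in \S\ref{Choices}. We put $Q=\prod Q_v$.
\item $v_0$ is a finite place of least norm at which $\chi$ is unramified, so $p_{v_0}\ll\log2Q$.
\item $N_v=\Cond(\pi_v)$ for finite $v\ne v_0$, $N_{v_0}=\max(\Cond(\pi_{v_0}),p_{v_0})$, and $N_v=1$ for $v\mid\infty$. We put $N=\prod N_v$.
\item $S$ consists of the infinite places and the places with $N_vQ_v>1$. We let $R$ be the product of $p_v$ over the finite $v\in S$. The ideals $\id l,\id a,\id d,\id e$ are always integral and prime to $S$.
\item A product $H=\prod_{v\in S}H_v$ is \emph{admissible} if $1\le H_v\le Q_v$ and $H_v$ is a power of $p_v$ for finite $v$. We let $H^\flat$ be the product of $\min(Q_v,p_v^2)$ over the finite $v$ with $N_v=1$ and $H_v=Q_v$.
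\item $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $\bar n(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$.
\end{itemize}
The convexity bound $(\Cond(\pi)Q^2)^{1/4+\epsilon}$ implies the theorem unless
$$\Cond(\pi_\infty)\le Q,\qquad N\le Q^{3/8},$$
which we assume from now on. We write $X\lle Y$ if $|X|\ll_{F,\epsilon}\Cond(\pi_\infty)^{C}Q^\epsilon Y$ for an absolute $C$ and every $\epsilon>0$.

Three standard facts are used throughout. First, $O(1)^{|S|}\lle1$. Second, there are $\lle1$ integral ideals of norm $Q^{O(1)}$ supported on $S$. Third, an adelic box $\{|x|_v\le B_v\}$ of volume $B=\prod B_v$ contains $O(B)$ nonzero elements of $F$, and each of its translates contains $O(1+B)$ elements of $F$.

\begin{proposition}\label{Key}
Let $H$ be admissible. Let each of $A,D\le Q^{O(1)}$ be equal to $1$ or at least $N^2$. Then
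$$|L(1/2,\pi\otimes\chi)|^2\lle\frac{NH}{\sqrt{AD}}+N^{3/2}Q^{1/2}+Q\sqrt{\frac{AD}H}\;\mathcal R,$$
where $\mathcal R=\mathcal R(A,D)$ may be any of the following:
\begin{itemize}
\item[(a)] $\mathcal R=N^{1/2}$;
\item[(b)] $\displaystyle\mathcal R=N\Big(1+\frac{H^3}{Q^2AD^2}\Big)^{\frac1{2k}}\big(A^{1-k}+\eta\big)^{\frac1{2k}}$, with $k\in\{3,4,5\}$ and $\eta=(H^\flat)^{-1/2}$;
\item[(c)] the expression in {\rm(b)} with $k=4$ and $\eta=NRA\,H^{-c}$, for an absolute constant $0<c<1$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
Write $\mathcal L=|L(1/2,\pi\otimes\chi)|^2$. We apply (a) with $D=1$, first with $A=1$ and then with $\sqrt A=\max(N,N^{1/4}H^{3/4}Q^{-1/2})$. This gives
\begin{align}
\mathcal L&\lle NH+N^{1/2}QH^{-1/2}+N^{3/2}Q^{1/2},\label{B1}\\
\mathcal L&\lle N^{3/4}Q^{1/2}H^{1/4}+N^{3/2}QH^{-1/2}.\label{B2}
\end{align}

(1) We must show that $\mathcal L\lle N^{5/4}Q^{23/32}$. If $N\ge Q^{1/16}$, this follows from \eqref{B2} with $H=Q$. So let $N<Q^{1/16}$. If some admissible $H$ lies in $[Q^{9/16},Q^{7/8}]$, we conclude by \eqref{B1} when $H\le Q^{23/32}$ and by \eqref{B2} otherwise.

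Suppose that this interval contains no admissible number. Let $H$ be the product of the $Q_v$ over the finite places with $p_v>Q^{5/16}$. One can pass from $H$ to $Q$ through admissible numbers by ratios at most $Q^{5/16}$, so $H>Q^{7/8}$. None of these $Q_v$ is divisible by $p_v^3$, since $p_v^2$ would then lie in the interval. Also $N_v=1$ at these places. Hence $H^\flat=H$. We use (b) with
$$k=3,\qquad A=H^{1/4},\qquad D=H^{21/16}Q^{-1}.$$
Both $A$ and $D$ exceed $Q^{1/8}>N^2$. We have $H^3/(Q^2AD^2)=H^{1/8}$, so $\mathcal R\ll NH^{-1/16}$. Since $\sqrt{AD}=H^{25/32}Q^{-1/2}$, we get
$$\mathcal L\lle NQ^{1/2}H^{7/32}+N^{3/2}Q^{1/2}\ll NQ^{23/32}.$$

(2) Put $\gamma=c/400$. By convexity we may assume $N\le Q^\gamma$. Some admissible $H$ lies in $[Q^{2/3}P^{-2/3},Q^{2/3}P^{1/3}]$, so \eqref{B1} gives $\mathcal L\lle N^2Q^{2/3}P^{1/3}$. This suffices if $P>Q^\gamma$.

Let $P\le Q^\gamma$. We take $k=4$, $A=Q^{3\gamma}$, $D=1$ and an admissible $H\in[Q^{2/3+\gamma}/P,Q^{2/3+\gamma}]$. If $\eta\le A^{-3}=Q^{-9\gamma}$, the proposition gives
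$$\mathcal L\lle N^2P^{1/2}Q^{2/3-\gamma/8},$$
as required. When $R\le Q^{c/4}$, the value of $\eta$ in (c) satisfies this condition.

When $R>Q^{c/4}$, discard the places with $N_v>1$ or $Q_v>p_v^{8/c}$. They contribute at most $NQ^{c/8}$ to $R$, so the other places contribute at least $Q^{c/10}$. Among the latter we choose a set with $Q^{18\gamma}\le\prod p_v\le Q^{19\gamma}$. For this set $\prod Q_v\le Q^{1/2}$, so we can choose $H$ as above with $H_v=Q_v$ on it. Then $H^\flat\ge Q^{18\gamma}$, and (b) applies.

(3) The number $H$ is admissible and $H^\flat\ge H/N^2$. We use (b) with $D=1$ and
$$A=N^2\big(1+\min(H^{1/(2k-2)},H^3Q^{-2})\big).$$
Up to a bounded power of $N$, the result is
$$\mathcal L\lle H^{1-\frac1{4(k-1)}}+QH^{-1/2}+QH^{-1/2}(H^3Q^{-2})^{\frac1{2k}}.$$
The last term dominates the middle one, and the claim follows.
\end{proof}

\subsection{Setup}

In \S\ref{Choices} we choose a vector $\varphi\in\pi$ and an idele $T$ with $|T_v|_v=Q_v$. Put $g_T=n(1)a(T)^{-1}$. Fix a real $w\in C_c^\infty(\mathbb R_{>0})$ with $\sum_{n\in\mathbb Z}w(2^ny)=1$, and set
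$$\mathcal P_Y(\varphi)=\int_{F^\times\backslash\A^\times}\varphi(a(y)g_T)\,\chi(y)\,w(|y|/Y)\,d^\times y.$$
Lemma \ref{Trunc} shows that for some $Y\in[Q^{-1/2},Q^{1/2}]$
\begin{equation}\label{Red}
L(1/2,\pi\otimes\chi)\lle Q^{1/2}|\mathcal P_Y(\varphi)|+N^{3/4}Q^{1/4}.
\end{equation}

Test functions transform by $\bar\omega$ under the center, and $\phi^*(g)=\overline{\phi(g^{-1})}$. Outside $S$ we use the normalized Hecke functions
$$f_{\id l}(g)=(\Nr\id l)^{-1/2}\int\mathbf 1_{\id l}(\zeta g)\,\omega(\zeta)\,d^\times\zeta,$$
where $\mathbf 1_{\id l}$ is the indicator of the integral matrices whose determinant generates $\id l$. They act on $\varphi$ by the Hecke eigenvalues $\lambda_\pi(\id l)$, and
$$f_{\id l}^*=\bar\omega(\id l)f_{\id l},\qquad f_{\id l}*f_{\id l'}=\sum_{\id e\mid(\id l,\id l')}\omega(\id e)f_{\id l\id l'\id e^{-2}}.$$
Choose $x_{\id l}$ of modulus $1$ with $x_{\id l}\lambda_\pi(\id l)=|\lambda_\pi(\id l)|$, and put $\phi_X=\sum_{\Nr\id l\le\sqrt X}x_{\id l}f_{\id l}$. The relations above give
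\begin{equation}\label{Beta}
\phi_X*\phi_X^*=\sum_{\Nr\id l\le X}\beta_X(\id l)f_{\id l},\qquad\beta_X(\id l)\lle(X/\Nr\id l)^{1/2}.
\end{equation}
Our amplifier is $\phi_A*\phi_D$. Enlarging $A$ and $D$ by factors $\lle1$ does not affect Proposition \ref{Key}. By Lemma \ref{Amp} we may therefore assume that its eigenvalue on $\varphi$ is $\succcurlyeq\sqrt{AD}$.

By \S\ref{Choices}, $\varphi$ is a sum of $O(1)$ vectors $\pi(\phi_S)\varphi'$, where $\varphi'$ is spherical outside $S$ and $\|\varphi'\|\lle1$. For such a $\phi_S$ put $f_S=\phi_S*\phi_S^*$ and
\begin{equation}\label{Test}
f=f_S\otimes\sum_{\id e,\id a,\id d}\omega(\id e)\,\beta_A(\id e\id a)\,\beta_D(\id e\id d)\,f_{\id a\id d}.
\end{equation}
Thus $f=\phi*\phi^*$ with $\phi=\phi_S\otimes(\phi_A*\phi_D)$. Write $f^T(g)=f(g_T^{-1}gg_T)$ and
$$J(f)=\iint_{(F^\times\backslash\A^\times)^2}\sum_{\gamma\in\PGL_2(F)}f^T\big(a(y_1)^{-1}\gamma a(y_2)\big)\,\chi\Big(\frac{y_1}{y_2}\Big)w\Big(\frac{|y_1|}Y\Big)w\Big(\frac{|y_2|}Y\Big)\,d^\times y_1\,d^\times y_2 .$$
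Express $\pi(\phi)\varphi'$ by the automorphic kernel of $\phi$ and apply the Cauchy--Schwarz inequality. This gives $|\mathcal P_Y(\pi(\phi)\varphi')|^2\le\|\varphi'\|^2J(f)$. Hence, for one of these $f$,
\begin{equation}\label{CS}
|L(1/2,\pi\otimes\chi)|^2\lle\frac Q{AD}\,J(f)+N^{3/2}Q^{1/2}.
\end{equation}

Because $f^T_{v_0}$ is supported on an Iwahori subgroup modulo the center, only matrices $\gamma$ with nonzero diagonal entries contribute. Their double cosets under the diagonal torus are represented by the \emph{singular} elements $1$, $n(1)$, $\bar n(1)$ and the \emph{regular} elements
$$\gamma_z=\begin{pmatrix}1-z&-z\\1&1\end{pmatrix},\qquad z\in F\setminus\{0,1\}.$$
For $\gamma\ne1$ we unfold and apply Mellin inversion to both factors $w$. With $\chi_j=\chi|\cdot|^{s_j}$, the orbit of $\gamma$ becomes an integral over $s_1,s_2$, against a rapidly decreasing function, of $Y^{s_2-s_1}\prod_vO_v(\gamma)$. Here
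$$O_v(\gamma)=\iint_{(F_v^\times)^2}f_v^T\big(a(y_1)^{-1}\gamma a(y_2)\big)\,\chi_1(y_1)\chi_2(y_2)^{-1}\,d^\times y_1\,d^\times y_2 .$$
For regular orbits the integrand has compact support. We then take $\Re s_1=\Re s_2=0$ and write $O_v(z)=O_v(\gamma_z)$. All our bounds are polynomial in $s_1,s_2$, and we suppress this dependence.

For $v\notin S$, the function $f_{\id l}$ and $l=v(\id l)$, summation over the valuations of the two bottom entries gives
$$O_v(z)=p_v^{-l/2}\chi_1(\varpi_v)^{-l}\sum_{i=0}^{v(z)+l}(\chi_1\chi_2^{-1})(\varpi_v)^i\sum_{j=0}^{v(1-z)+l}(\omega\chi_1\chi_2)(\varpi_v)^j.$$
So the sum over the regular orbits for $f_S\otimes f_{\id l}$ is $(\Nr\id l)^{-1/2}\bar\chi_1(\id l)\,G(\id l)$, where
\begin{equation}\label{GDef}
G(\id l)=\sum_{z\in F\setminus\{0,1\}}\sigma(z\id l)\,\sigma'((1-z)\id l)\prod_{v\in S}O_v(z).
\end{equation}
The functions $\sigma,\sigma'$ depend only on the prime-to-$S$ part of a fractional ideal. They vanish unless that part is integral, and they are bounded by its number of divisors.

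\subsection{Proof of the Main Estimate}

\begin{proof}[Proof of Proposition \ref{Key}]
By \eqref{Beta}, the total coefficient of $f_{\id l}$ in \eqref{Test} is $\lle(AD/\Nr\id l)^{1/2}$, and it vanishes for $\Nr\id l>AD$. By Lemma \ref{Sing}, the singular orbits therefore contribute
$$\lle\sqrt{AD}\,NH/Q+AD\,NQ^{-1/2}$$
to $J(f)$.

For the regular orbits, fix $\id e$ and dyadic ranges $\Nr\id a\asymp A'\le A$ and $\Nr\id d\asymp D'\le D$. Their contribution is
$$\lle\frac{\sqrt{AD}}{\Nr\id e\cdot A'D'}\Big|\sum_{\id a,\id d}u(\id a)u'(\id d)G(\id a\id d)\Big|,\qquad|u|,|u'|\le1.$$
The inner sum is $\lle(A'D')^2H^{-1/2}\mathcal R(A',D')$. This is Lemma \ref{Triv} in case (a), and Lemma \ref{TriLem} in cases (b) and (c). The quantity $A'D'\mathcal R(A',D')$ increases in both variables. So the regular orbits contribute $\lle(AD)^{3/2}H^{-1/2}\mathcal R(A,D)$. Inserting both bounds in \eqref{CS} proves the proposition.
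\end{proof}

\section{Local Choices and Estimates}

In this section $v\in S$ is fixed and omitted from the notation. We put $M=Q/(NH)$, so $M\ge1/N$. At infinite places, implied constants may depend polynomially, with absolutely bounded degree, on $\Cond(\pi_v)$ and on the Mellin variables.

\subsection{Test Vectors and Test Functions}\label{Choices}

Let $\psi$ be the standard additive character. At finite places we normalize it to be unramified; this changes global zeta integrals by a harmless factor depending on the different. Let $W$ be the Kirillov function of $\varphi$, and put
$$\ell(s)=\int W(y)\,\psi(Ty)\,\chi(y)\,|y|^s\,d^\times y.$$

At every finite place, including those outside $S$, we take the new vector with $W(1)=1$. If $Q=1$ we put $T=1$, and then $\ell(s)=L_v(1/2+s,\pi\otimes\chi)$. If $Q>1$ we take any $T$ with $|T|=Q$. Then only units contribute to $\ell(s)$, which is a Gauss sum of size $\asymp Q^{-1/2}$.

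At an infinite place, define $T_0$ by $\chi(y)=\psi(-T_0\log y)$ near $y=1$, and fix a bump function $W_0$ at $1$. If $|T_0|$ exceeds a large constant, take $T=T_0$ and $W=W_0$. Otherwise take $T=1$ and $W=W_0\bar\chi\bar\psi$. Put $Q=|T|$. Stationary phase gives
\begin{equation}\label{LocZeta}
|\ell(0)|\asymp Q^{-1/2},\qquad\ell(s)\ll Q^{-1/2}\quad(|\Re s|\le1).
\end{equation}
Each derivative of $\varphi$ of bounded order has norm $\lle1$. This follows from the Rankin--Selberg formula for the norm, the bound $L(1,\pi,\Ad)\lle1$ and the formulas for the Lie algebra action in the Kirillov model; see \cite[\S2.2, \S3.2]{MV}.

Fix $\mu\in F_v$ with $|\mu|=NH$. At a finite place let $\phi$ be the normalized idempotent of the group $K_0(\mu)$, with character $\bar\omega$ on the lower right entry and on the center. It fixes $\varphi$, and $f=\phi$. On the big cell it has the form
\begin{equation}\label{Shape}
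f\big(\zeta\,n(x)a(y)\bar n(x')\big)=\bar\omega(\zeta)\,NH\,f^\flat(x,y,\mu x').
\end{equation}
If $NH>1$, this cell contains the support and $f^\flat$ is a bounded multiple of the indicator of $\id o_v\times\id o_v^\times\times\id o_v$. If $NH=1$, then $\phi$ is the unit of the spherical Hecke algebra, and the same description holds on the matrices in $\GL_2(\id o_v)$ whose lower right entry is a unit, modulo the center.

At an infinite place, write the Dirac mass on $\mathbb R$ as $b_0+b_1^{(102)}$, with $b_0,b_1$ of class $C^{100}$ and of small support. Apply this identity successively along real bases of the Lie algebras of $n(\cdot)$, $a(\cdot)$ and $\bar n(\cdot/\mu)$. This expresses $\varphi$ as a sum of $O(1)$ vectors $\pi(\phi)\varphi'$, with $\varphi'$ a derivative of $\varphi$ and $\phi$ of the form \eqref{Shape}. In the coordinates $(x,y,\mu x')$ the group law is smooth, uniformly in $|\mu|\ge1$. So $f=\phi*\phi^*$ also has the form \eqref{Shape}, with $f^\flat$ supported in a small fixed neighborhood of $(0,1,0)$ and bounded in $C^{100}$.

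\subsection{Orbital Integrals}

We have
\begin{equation}\label{Conj}
g_T^{-1}\begin{pmatrix}a&b\\c&d\end{pmatrix}g_T=\begin{pmatrix}a-c&T(a+b-c-d)\\c/T&c+d\end{pmatrix}.
\end{equation}
Two \emph{special cases} at finite places can be read off directly.

\emph{The case $Q=1$.} The support conditions are $|z|\le|y_1|=|y_2|\le1/N$. So $O(z)$ depends only on $|z|$, vanishes for $|z|>1/N$, and is $\ll N(1+\log_p(1/(N|z|)))$.

\emph{The case $NH=1$ and $|z|\ge Q^2$.} Scale the matrix to have unit determinant. Then $|z|=|bc|$, and the support conditions force $|z|=Q^2$ and $|c|=Q$. They are then equivalent to $|y_2+1|\le1/Q$ and $|y_1/(1-z)-1|\le1/Q$. So $O(z)=\chi(z)O(Q^{-2})$, where the last factor does not depend on $z$. The matrices in the support with $|c+d|<1$ have $|c|=Q$ and $|z|=Q^2$, so they occur only in this case.

In all other cases substitute $y_2=t/(1-t)$ and $y_1=(t-z)/(1+u)$, and put $t'=z/t$. The matrix \eqref{Conj} becomes
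$$(1-t)^{-1}\,n(Tu)\,a\Big((1+u)\frac{1-t}{1-t'}\Big)\,\bar n(t/T).$$
Integration over $u$ gives
\begin{equation}\label{Euler}
O(z)=\frac1M\int h\Big(\frac{1-t}{1-t'},\frac{\mu t}T\Big)|t|^{s_1-s_2}|1-t|^{s_1+s_2}\,\omega(1-t)\,\chi(\Theta)\,\frac{dt}{|t(1-t)|},
\end{equation}
where
$$\Theta=(1-t)(1-t')=1+z-t-z/t.$$
At a finite place $h$ is a bounded multiple of the indicator of $\id o_v^\times\times\id o_v$. At an infinite place it is supported near $(1,0)$ and has bounded derivatives. In particular $|t|\le M$ and $|1-t|\asymp|1-t'|$ on the support, with equality in the second relation at finite places.

Put
$$Z=\max(1,|z|),\qquad\rho=\min(1,|z|,|1-z|).$$
Let $\rho_*=1$ if $v<\infty$ and $\rho=1/p$, and let $\rho_*=\rho$ otherwise.

\begin{lemma}\label{Size}
We have $O(z)=0$ unless $Z\ll(Q/H)^2$. Moreover
$$O(z)\ll(N/H)^{1/2}|z(1-z)|^{-1/2}\qquad\text{and}\qquad O(z)\ll NQ^{-1/2}Z^{-3/4}\rho_*^{-1/4}.$$
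\end{lemma}

\begin{proof}
The special cases are clear, and the support condition follows from \eqref{Euler}. Divide the domain into \emph{shells} on which $|t|$ and $|1-t|$ are constant. At infinite places we use a smooth dyadic partition, and read the relations below up to constants. On a shell put
$$r=\max(|t|,|t'|),\quad\varrho=\min(|t|,|1-t|),\quad\lambda=Q\min(r,1/r),\quad\nu=\max\big(1,N\min(1,|t|)\big).$$
There are three types of shells.
\begin{itemize}
\item[(I)] $|t|=|t'|=r>1$. Here $r^2=|z|$ and $r\le M$.
\item[(II)] $r\le1$ and $|1-t|=1$. Here $r\ge|z|^{1/2}$ and $r\ge|z|/M$.
\item[(III)] $|1-z|\le|1-t|<1$. Here $r=1\le M$.
\end{itemize}
A shell has measure $\ll1/\max(1,r)$. We claim that the mean of the integrand over it is
\begin{equation}\label{Shell}
\ll(\nu/\lambda)^{1/2},
\end{equation}
except when $v<\infty$, $Q=p$ and $|1-z|<|1-t|<1$.

We may assume $\lambda>\nu$. We have
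\begin{equation}\label{Taylor}
\frac{\Theta(t+u)}{\Theta(t)}=1+\frac{(t'-t)u}{t\,\Theta}-\frac{t'u^2}{t(t+u)\Theta}.
\end{equation}
For $|u|=\theta\varrho$ with $\theta<1$, the linear term has size $\theta\kappa\lambda/Q$, where $\kappa=|t-t'|/\min(r,|1-t|)\le1$. The last term has size at most $\theta^2\lambda/Q$, with equality when $|t'|=r$. The latter condition holds whenever $\kappa<1$. The set where $\kappa\le\kappa_0$ has relative measure $O(\kappa_0)$.

Let $v\mid\infty$. The amplitude is smooth at scale $\varrho$, because $|t|,|1-t|,|t-z|\gg\varrho$. After rescaling by $\varrho$, the phase of $\chi(\Theta)$ has derivatives $O(\lambda)$, and by \eqref{Taylor} its first or second derivative is $\gg\lambda$ at each point. Stationary phase gives \eqref{Shell}. At a complex place the phase is the real part of a holomorphic function, so the same argument applies.

Let $v<\infty$, and let $\theta$ be the largest power of $p$ with $\theta\le\min(1/\nu,\lambda^{-1/2})$. On a disc of radius $\theta\varrho$ the amplitude and $\omega(1-t)$ are constant, and $\chi$ does not see the last term of \eqref{Taylor}. The integral over the disc therefore vanishes unless $\kappa\le1/(\theta\lambda)$. So the mean is $\ll1/(\theta\lambda)$. This proves \eqref{Shell} unless $\nu=1$, $p$ is odd and $\lambda$ is an odd power of $p$. There remain three cases.

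If $\lambda\ge p^3$, the surviving discs are $|t-\tau|\le\varrho(p/\lambda)^{1/2}$ with $\tau^2=z$. There $\Theta=(1-\tau)^2-(t-\tau)^2/t$, so the integral is a quadratic Gauss sum and saves the missing factor $p^{1/2}$.

If $\lambda=p<Q$, then $\max(|t|,|t'|)=|1+z|p/Q$. Since $\chi(1+x)$ is additive for $|x|\le p/Q$, the mean is a normalized Kloosterman or Ramanujan sum.

If $Q=p$, the mean is a normalized sum of $\chi$ at a rational function over the residue field. Outside the exceptional case this function has a simple zero or pole.

Weil's bound settles the last two cases, and the claim follows.

We now sum over the shells. Type (I) contributes
$$\ll M^{-1}r^{-1}(Nr/Q)^{1/2}\ll(N/Q)^{1/2}r^{-3/2}\ll(N/H)^{1/2}r^{-2}.$$
For type (II) we have $\nu\le Q/H=NM$, so a shell contributes $\ll(N/(MQr))^{1/2}$. The sum is geometric. It is $\ll(N/(Q|z|))^{1/2}$ by $r\ge|z|/M$, and $\ll NQ^{-1/2}\rho_*^{-1/4}$ by $r\ge|z|^{1/2}$. Here we note that $r=1$ if $v<\infty$ and $|z|=1/p$. There are $O(1+\log_p(1/\rho))$ shells of type (III). Each contributes $\ll(N/Q)^{1/2}$, or $\ll1$ in the exceptional case, which requires $\rho\le p^{-2}$. Their total is $\ll(N/Q)^{1/2}\rho_*^{-1/4}$. Both bounds follow.
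\end{proof}

A \emph{region} at a finite place is a set on which $|z|$ and $|1-z|$ are constant. At an infinite place it is the support of one member of a smooth dyadic partition of unity on $F_v\setminus\{0,1\}$, adapted to $0$, $1$ and $\infty$. We treat $Z$ and $\rho$ as constant on a region. We define a function $K$, supported on the region, by
\begin{equation}\label{KDef}
(\text{cutoff of the region})\cdot O(z)=NQ^{-1/2}Z^{-3/4}\rho_*^{-1/4}\,\chi(z)\,K(z).
\end{equation}
In the two special cases $K$ is constant on the region, and we extend it by this constant to the disc $|z|\le Z\rho$. Put $\Lambda=Q/\sqrt Z$, so that $\Lambda\gg H$.

\begin{lemma}\label{Smooth}
The function $K$ is $O(1)$ and is supported in a disc of radius $O(Z\rho)$. If $v<\infty$, it is invariant under translations of size at most $Z\rho/\Lambda$. If $v\mid\infty$, its derivatives of order at most $2$, normalized to the scale $Z\rho/\Lambda$, are $O(1)$. They are given by integrals of the same form as $K$, with other smooth amplitudes.
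\end{lemma}

\begin{proof}
Boundedness is Lemma \ref{Size}, and the special cases are clear. Otherwise $K$ is given by \eqref{Euler} with $\chi(\Theta/z)$ in place of $\chi(\Theta)$. Replacing $z$ by $z+u$ multiplies $\Theta/z$ by
$$1-\frac{ut}{(t-z)(z+u)}.$$
On the support, $|(t-z)z/t|\asymp|1-t||z|\gg\rho Z^{3/2}$ and $|t-z|\gg\rho Z$. At finite places both inequalities hold with constant $1$ and $\Lambda>1$, which gives the invariance. At infinite places, a normalized derivative changes the amplitude into another one that is smooth at scale $\varrho$. The proof of Lemma \ref{Size} then applies again.
\end{proof}

From now on, at an infinite place, $K$ may also denote one of these normalized derivatives.

\begin{lemma}\label{Unip}
Let $\epsilon>0$ be small. We have $O(\bar n(1))\ll N/Q$ for $\Re s_1=-\Re s_2=(1+\epsilon)/2$, and $O(n(1))\ll N/Q$ for $\Re s_2=-\Re s_1=(1+\epsilon)/2$.
\end{lemma}

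\begin{proof}
For finite $v$ with $Q=1$ the trivial bound suffices. Otherwise $O(\bar n(1))$ is \eqref{Euler} at $z=0$. For $O(n(1))$ we substitute $y_1^{-1}=(1+u)t$ and $y_2/y_1=(1+u)(1-t)$. Both integrals take the form
$$\frac1M\int b(t)\,\xi(1-t)\,|t|^s\,d^\times t,\qquad\Re s=1+\epsilon,$$
with $\xi=\omega\chi$ and $\xi=\bar\chi$ respectively. At infinite places $b$ is smooth and supported near $0$. At finite places it is a bounded multiple of the indicator of $|1-t|=1$, with the additional condition $|t|\le M$ in the first case.

If $v\mid\infty$, integration by parts bounds the integral by $O(1/Q)$. If $v<\infty$ and $\xi$ has conductor $Q$, only $|t|\le p/Q$ contributes, and we get the same bound. The result is then $\ll1/(MQ)\le N/Q$. In the remaining case $\omega\chi$ does not have conductor $Q$, so $N\ge Q$. The trivial bound is then $\ll1\le N/Q$.
\end{proof}

\subsection{Integrals along Closed Walks}

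Fix a region and $k\in\{3,4,5\}$. Let $A_v\ge1$, with $A_v=1$ if $v<\infty$. A \emph{walk} is a tuple $\mathbf i=(i_1,j_1,\dots,i_k,j_k)$ in $\id o$. It has $2k$ edges $e=(i_e,j_e)$. These are the pairs $(i_n,j_n)$, with sign $\varepsilon_e=1$, and the pairs $(i_{n+1},j_n)$, with sign $\varepsilon_e=-1$; indices are taken modulo $k$. We require $a_e=i_e-j_e$ to satisfy $|a_e|\asymp A_v$, and to be a unit if $v<\infty$. Put
$$z_e=\frac{x+i_e}{a_e},\qquad I(\mathbf i)=\frac1{Z\rho A_v}\int_{F_v}\prod_{\varepsilon_e=1}K(z_e)\prod_{\varepsilon_e=-1}\overline{K(z_e)}\,dx.$$
By Lemma \ref{Smooth}, $I(\mathbf i)\ll1$.

Write $\Theta_e=(1-t_e)(1-z_e/t_e)$. At a point $t_e=\tau_e$ with $\tau_e^2=z_e$ we have
$$\frac{\partial}{\partial x}\log\frac{\Theta_e}{z_e}=\frac1{\tau_e(x+j_e)}+\frac1{x+j_e}-\frac1{x+i_e}.$$
The last two terms cancel in the signed sum over the edges, which is therefore
\begin{equation}\label{Phi}
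\Phi=\sum_e\frac{\varepsilon_e}{\tau_e(x+j_e)}=\sum_e\pm\sqrt{b_e},\qquad b_e=\frac{a_e}{(x+j_e)^2(x+i_e)}.
\end{equation}
Let $\Delta(\mathbf b)=\prod_\pm\sum_e\pm\sqrt{b_e}$, the product being over all choices of signs. It is a homogeneous polynomial with integer coefficients, of degree $m=2^{2k-1}$. Hence
$$\Psi(x)=\Delta(\mathbf b)\prod_e\big((x+j_e)^2(x+i_e)\big)^m$$
is a polynomial of degree at most $n=(6k-3)m$. Its coefficient of $x^n$ is $\Delta(\mathbf a)$.

Call the walk \emph{degenerate} at a finite place if, after reduction modulo the prime, every unordered pair $\{i_e,j_e\}$ occurs at least twice.

\begin{lemma}\label{Full}
Let $v<\infty$, $N=1$, $H=Q>1$ and $\rho=1$. If the walk is not degenerate, then $I(\mathbf i)\ll\min(Q,p^2)^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd. Here $M=Z=1$. Up to a bounded constant,
$$K(z)=Q^{1/2}\,\bar\chi(z)\int_{|t|=|1-t|=|1-t'|=1}\chi(\Theta)\,dt\qquad(|z|=|1-z|=1).$$
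The factors $\bar\chi(z_e)$ contribute a constant to the product over the edges. Let $(i,j)$ be an edge whose unordered pair occurs only once modulo the prime.

Suppose first that $Q=p$. The sum $p^{-1/2}\sum_{tt'=z}\chi((1-t)(1-t'))$ is, up to a factor of modulus $1$, the normalized trace function of the hypergeometric sheaf with characters $(1,1;\chi,\chi)$. By \cite[(8.2.7) and Theorem 8.4.2]{Ka}, this sheaf is lisse of rank $2$ on $\mathbb P^1\setminus\{0,1,\infty\}$, tame, pure, and geometrically irreducible. Its geometric monodromy group is topologically generated by suitable generators of inertia at $0$ and at $1$. By irreducibility these two elements do not commute.

The product over the edges is the trace function of a tensor product $\mathcal G$ of weight $0$. The factor attached to $e$ is lisse on the affine line away from $x=-i_e$ and $x=-j_e$. In the geometric fundamental group of the complement of all these points, let $\Gamma_i$ and $\Gamma_j$ be the closed normal subgroups generated by inertia at $-i$ and at $-j$. Put $\Gamma=[\Gamma_i,\Gamma_j]$. Every other edge misses $i$ or $j$, so $\Gamma$ acts trivially on its factor. On the factor attached to $(i,j)$, the normal subgroup $\Gamma$ acts nontrivially, so by irreducibility it has no invariants. The same holds for the dual. Hence $H_c^2(\mathcal G)=0$. Since $\mathcal G$ is tame, of bounded rank and with boundedly many singularities, Deligne's theorem gives $I(\mathbf i)\ll p^{-1/2}$.

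Suppose next that $Q\ge p^2$. By the proof of \eqref{Shell}, only the residue classes $t\equiv\tau$ with $\tau^2\equiv z$ contribute to $K(z)$, and each contributes $O(1)$. Fix the class of $x$ modulo the prime, and one class $\tau_e$ for each edge. Replacing $x$ by $x+u$ with $|u|\le p/Q$ multiplies the corresponding part of the integrand by $\chi(1+u\Phi)$. This part therefore integrates to zero unless $\Psi(x)\equiv0$.

The functions $(x+i')^{-1/2}$, for distinct $i'$, are linearly independent over the rational functions on the algebraic closure of the residue field. For every choice of signs, the coefficient of $(x+i)^{-1/2}$ in \eqref{Phi} has a pole at $x=-j$. So $\Psi$ is nonzero modulo the prime. Only $O(1)$ classes of $x$ survive, and $I(\mathbf i)\ll1/p$.
\end{proof}

\begin{lemma}\label{Deep}
Let $k=4$ and $\Delta(\mathbf a)\ne0$, and put $B=pN/\rho$. At every place of $S$,
$$I(\mathbf i)\ll B^{O(1)}H^{-\frac1{2n}}\big(A_v^m/|\Delta(\mathbf a)|\big)^{\frac1n}.$$
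\end{lemma}

\begin{proof}
Since $|\Delta(\mathbf a)|\ll A_v^m$, the bound is trivial if $H=1$. This covers the special cases. Otherwise insert \eqref{Euler} for each edge. On the support, $|t_e|$ and $|1-t_e|$ lie between $\rho\sqrt Z$ and $\sqrt Z$, up to constants. Rescale $x$ by $ZA_v$ and each $t_e$ by $\sqrt Z$. The constant in front of each integral is then $\ll B^{O(1)}\Lambda^{1/2}$, because $\sqrt Z\ll NM$. Hence
$$I(\mathbf i)\ll B^{O(1)}\Lambda^4\,\Big|\int b(\mathbf y)\,\chi\Big(\prod_e(\Theta_e/z_e)^{\varepsilon_e}\Big)\,d\mathbf y\Big|,$$
where $\mathbf y$ runs over a set of diameter $B^{O(1)}$ in $F_v^9$. The amplitude $b$ is bounded and is smooth, or locally constant, at scale $B^{-O(1)}$.

We have $\Theta/z=1+(1-t-t')/z$. So the logarithm of the argument of $\chi$ has Taylor coefficients of positive order $\ll Z^{-1/2}B^{O(1)}$. Let $\nabla$ be the size of its gradient, multiplied by $Z^{1/2}$. On polydiscs of radius $\Lambda^{-1/2}B^{-O(1)}$ the phase is linear, up to a term that is trivial at finite places and can be put into the amplitude at infinite places. Orthogonality, respectively integration by parts, on each polydisc gives
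\begin{equation}\label{Sub}
I(\mathbf i)\ll B^{O(1)}\Lambda^4\int(1+\Lambda^{1/2}\nabla)^{-10}\,d\mathbf y.
\end{equation}

Suppose that $\nabla\le\theta$. The derivatives in $t_e$ show that $|t_e-\tau_e|\le B^{O(1)}\theta\sqrt Z$ for square roots $\tau_e\in\bar F_v$ of the $z_e$. For fixed $x$ this restricts the $t_e$ to a set of measure $B^{O(1)}\theta^8$. The derivative in $x$ then gives $|\Phi|\le B^{O(1)}\theta Z^{-3/2}A_v^{-1}$. For every choice of signs, the sum in \eqref{Phi} is $\le B^{O(1)}Z^{-3/2}A_v^{-1}$. Therefore
$$|\Psi(x)|\le B^{O(1)}\,\theta\,(ZA_v)^nA_v^m.$$
So $x$ lies within $B^{O(1)}ZA_v(\theta A_v^m/|\Delta(\mathbf a)|)^{1/n}$ of one of the $n$ roots of $\Psi$. The set where $\nabla\le\theta$ thus has measure $\ll B^{O(1)}\theta^{8+1/n}(A_v^m/|\Delta(\mathbf a)|)^{1/n}$. We insert this in \eqref{Sub}, sum over dyadic $\theta\ge\Lambda^{-1/2}$, and use $\Lambda\gg H$.
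\end{proof}

\section{Global Estimates}

\subsection{Truncation}

\begin{lemma}\label{Trunc}
The bound \eqref{Red} holds for some $Y\in[Q^{-1/2},Q^{1/2}]$.
\end{lemma}

\begin{proof}
Let $\zeta(s)=\int\varphi(a(y)g_T)\chi(y)|y|^s\,d^\times y$. Let $L^*$ be the $L$-function of $\pi\otimes\chi$ without the Euler factors at the primes where $\chi$ ramifies. By unfolding and \S\ref{Choices},
$$\zeta(s)\lle(1+|s|)^{O(1)}Q^{\Re s-1/2}|L^*(1/2+s)|,\qquad L^*(1/2)\lle Q^{1/2}|\zeta(0)|.$$
Each omitted Euler factor is $O(1)$ at $1/2$, by the bounds towards Ramanujan \cite{BB}.

At $-\epsilon$, the inverse of an omitted factor is $\ll p_v^{2\epsilon}$, unless $\pi_v\otimes\chi_v$ is unramified and non-tempered. In that case $N_v\ge p_v^2$, and the inverse is $\ll N_v^{1/4+\epsilon}$. The functional equation therefore gives $L^*(-\epsilon+it)\lle(1+|t|)^{O(1)}N^{3/4}Q^{1+O(\epsilon)}$. Mellin inversion on the lines $\Re s=\pm(1/2+\epsilon)$ now yields
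$$\mathcal P_Y(\varphi)\lle Q^{O(\epsilon)}\min\big(Y^{-1/2-\epsilon},\,N^{3/4}Y^{1/2+\epsilon}\big).$$
Since $\zeta(0)=\sum_n\mathcal P_{2^n}(\varphi)$, the lemma follows.
\end{proof}

\subsection{Singular Orbits}

\begin{lemma}\label{Sing}
For $\Nr\id l\le Q^{O(1)}$, the singular orbits contribute
$$\lle NHQ^{-1}(\Nr\id l)^{-1/2}+NQ^{-1/2}$$
to $J(f_S\otimes f_{\id l})$.
\end{lemma}

\begin{proof}
The identity orbit is $\ll\prod_v\int|f_v^T(a(y))|\,d^\times y$. By \eqref{Conj}, the factor at $v\in S$ is $\ll N_vH_v/Q_v$. The other places give $\lle(\Nr\id l)^{-1/2}$.

For the unipotent orbits we use the contours of Lemma \ref{Unip}. The product over $v\notin S$ converges absolutely. It is bounded by $\zeta_F(1+\epsilon)(\Nr\id l)^{\epsilon/2}$ times the number of divisors of $\id l$. The places in $S$ give $\lle N/Q$, and $|Y^{s_2-s_1}|\le Q^{(1+\epsilon)/2}$.
\end{proof}

\subsection{Regular Orbits without Cancellation}

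\begin{lemma}\label{Triv}
For $\Nr\id l\le Q^{O(1)}$ we have $G(\id l)\lle(N/H)^{1/2}\,\Nr\id l$.
\end{lemma}

\begin{proof}
Let $\id m$ and $\id n$ be the prime-to-$S$ parts of $z\id l$ and $(1-z)\id l$. For the terms that occur in \eqref{GDef}, they are integral and of norm $Q^{O(1)}$. The first bound of Lemma \ref{Size} and the product formula give
$$G(\id l)\lle(N/H)^{1/2}\sum_z\frac{\Nr\id l}{\sqrt{\Nr\id m\,\Nr\id n}}\le(N/H)^{1/2}\,\Nr\id l\sum_z\Big(\frac1{\Nr\id m}+\frac1{\Nr\id n}\Big).$$
Here $|z|_v\ll Q_v^2$ for $v\in S$. Given $\id m$, there are therefore $\lle1$ choices for the ideal $z\id o$. Each of them has $\lle1$ generators in the prescribed archimedean box. The same applies to $\id n$ and $1-z$, so the last sum is $\lle1$.
\end{proof}

The same count shows that the $z$ occurring in $G(\id l)$, for all $\Nr\id l\le Q^{O(1)}$, lie in $\lle1$ products of local regions.

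\section{Bound of the Trilinear Sum}\label{Tri}

\begin{lemma}\label{TriLem}
Let $1\le A,D\le Q^{O(1)}$ and $|u|,|u'|\le1$. With $\mathcal R$ as in case {\rm(b)} or {\rm(c)} of Proposition \ref{Key},
$$\sum_{\Nr\id a\asymp A}\ \sum_{\Nr\id d\asymp D}u(\id a)\,u'(\id d)\,G(\id a\id d)\lle(AD)^2H^{-1/2}\,\mathcal R(A,D).$$
\end{lemma}

\begin{proof}
We may fix a region at each $v\in S$. Let $K$, $Z$, $\rho$, $\rho_*$ and $\Lambda=Q/\sqrt Z$ be the products of the local objects. Then $Z\lle(Q/H)^2$. Put $V=ZAD^2$.

\emph{Step 1: separation of variables.} Fix the ideal classes of $\id a$ and $\id d$. By the prime ideal theorem, each ideal class contains a prime outside $S$ of norm $\lle1$. So we can write $\id a\id c=a\id o$ and $\id d\id c'=d\id o$, with two fixed primes $\id c,\id c'$ of this kind. We multiply $a$ and $d$ by units, and change $A$ and $D$ by factors $\lle1$. We may then assume that
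$$|a|_v\asymp A_v=A^{[F_v:\mathbb R]/[F:\mathbb Q]}\qquad(v\mid\infty),$$
and likewise for $d$. At finite $v\in S$, both $a$ and $d$ are units, and we put $A_v=1$.

Substitute $z=x/a$. Then
$$z\id a\id d=x\id c^{-1}\id d,\qquad(1-z)\id a\id d=(x-a)\id c^{-1}\id d.$$
The factors $\chi_v(z)$ in \eqref{KDef} separate. The conditions defining the regions at finite places are conditions on $x$ and on $x-a$ separately. So our sum is $\lle NQ^{-1/2}Z^{-3/4}\rho_*^{-1/4}|\Sigma|$, where
$$\Sigma=\sum_{\id d}\sum_a\sum_{x\in F}u(a)\,\alpha_{\id d}(x)\,\alpha'_{\id d}(x-a)\,K(x/a).$$
All coefficients have modulus at most $1$, and we have renamed $u$. The functions $\alpha_{\id d}$ and $\alpha'_{\id d}$ are supported on those $x\ne0$ for which $x\id d$ is integral outside $S$. For $v\in S$ we may also assume that $|x|_v\ll|z|_vA_v$ on the first support and $|x|_v\ll|1-z|_vA_v$ on the second, for $z$ in the region. Counting nonzero points in boxes gives
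\begin{equation}\label{Supp}
\Big(\sum_{\id d,x}|\alpha_{\id d}(x)|^2\Big)\Big(\sum_{\id d,x}|\alpha'_{\id d}(x)|^2\Big)\lle\rho V^2.
\end{equation}

\emph{Step 2: decomposition into blocks.} Let $\mathcal I_0=\{i\in\id o:|i|_v\le A_v\text{ for }v\mid\infty\}$, which has $\asymp A$ elements. Let $\mathcal I\supset\mathcal I_0$ be a comparable box containing all $i-a$ with $i\in\mathcal I_0$. Extend $u$ by zero. For $x\in F_S=\prod_{v\in S}F_v$ define
$$\mathbf M_x=\Big(u(i-j)\,K\Big(\frac{x+i}{i-j}\Big)\Big)_{i\in\mathcal I_0,\ j\in\mathcal I}.$$
Averaging over the shifts $x\mapsto x+i$ gives
$$\Sigma=\frac1{|\mathcal I_0|}\sum_{(\id d,x)}\sum_{i,j}\alpha_{\id d}(x+i)\,\mathbf M_x(i,j)\,\alpha'_{\id d}(x+j).$$
Here $(\id d,x)$ runs over the $\lle V$ pairs for which $x\id d$ is integral outside $S$ and $|x|_v\ll Z_vA_v$ for $v\in S$. Put $\mathbf a(\id d,x)^2=A^{-1}\sum_{i\in\mathcal I}|\alpha_{\id d}(x+i)|^2\ll1$, and define $\mathbf a'$ likewise. Then $\Sigma\ll\sum\mathbf a\mathbf a'\|\mathbf M_x\|$, where $\|\cdot\|$ is the operator norm. H\"older's inequality with exponents $2k/(k-1)$, $2k/(k-1)$, $k$, together with \eqref{Supp}, gives
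\begin{equation}\label{Holder}
\Sigma\lle(\rho V^2)^{\frac{k-1}{2k}}\Big(\sum_{(\id d,x)}\|\mathbf M_x\|^k\Big)^{1/k}.
\end{equation}

\emph{Step 3: completion.} Divide $F_S$ into cells $\mathcal C$ of radius $Z_v\rho_vA_v/\Lambda_v$ at each $v$. Let $n(\mathcal C)$ be the number of our pairs with $x\in\mathcal C$. We claim that
\begin{equation}\label{Pairs}
\sum_{\mathcal C}n(\mathcal C)^2\lle V(1+V/\Lambda).
\end{equation}
Let $(\id d,x)$ and $(\id d',x')$ lie in the same cell, and let $d,d'$ be the chosen generators. There are $\lle V$ choices for $(dx,d')$. Since $dd'x'-dd'x$ lies in an adelic box of volume $\lle V/\Lambda$, there are then $\lle1+V/\Lambda$ choices for $dd'x'$. If this number is nonzero, $\id d$ divides its prime-to-$S$ part. This leaves $\lle1$ choices for $\id d$, and both pairs are then determined. The terms with $x'=0$ number $\lle D^2(1+ZAD/\Lambda)$. This proves \eqref{Pairs}.

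By Lemma \ref{Smooth}, $\mathbf M_x$ is constant on each cell in the finite variables. In the archimedean variables we apply the Sobolev inequality on a cube, which needs at most one derivative in each real coordinate. The normalized derivatives of $\mathbf M_x$ are matrices of the same kind. We then use $\|\mathbf M_x\|^{2k}\le\mathrm{tr}(\mathbf M_x\mathbf M_x^*)^k$, sum over all cells, and expand the trace. For one of the $O(1)$ choices of derivatives this gives
$$\sum_{\mathcal C}\sup_{x\in\mathcal C}\|\mathbf M_x\|^{2k}\lle\Lambda A^{2k}\mathcal E,\qquad\mathcal E=A^{-2k}\sum_{\mathbf i}\prod_{v\in S}|I_v(\mathbf i)|.$$
The last sum is over the walks in $\mathcal I$ whose differences $a_e$ lie in the support of $u$. By Cauchy--Schwarz, \eqref{Holder} and \eqref{Pairs},
$$\Sigma\lle\rho^{\frac{k-1}{2k}}\,VA\,\big((1+\Lambda/V)\,\mathcal E\big)^{\frac1{2k}}.$$
Put $\varsigma=\rho^{k-1}\rho_*^{-k/2}$. The contribution of our region is therefore
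$$\lle NQ^{-1/2}(AD)^2\Big(\Big(Z^{k/2}+\frac{QZ^{(k-3)/2}}{AD^2}\Big)\,\varsigma\,\mathcal E\Big)^{\frac1{2k}}.$$
As $k\ge3$, we may replace the displayed powers of $Z$ by those of $(Q/H)^2$. It remains to prove that
\begin{equation}\label{Goal}
\varsigma\,\mathcal E\lle A^{1-k}+\eta.
\end{equation}

\emph{Step 4: case} (b). We have $\varsigma_v\ll1$ for all $v$, and $\varsigma_v\le1/p_v$ at a finite place with $\rho_v<1$. Let $H_1$ be the part of $H^\flat$ coming from the places with $\rho_v=1$. Then $\varsigma\ll(H_1/H^\flat)^{1/2}$. So it suffices to show that $\mathcal E\lle A^{1-k}+H_1^{-1/2}$.

Let $\id g$ be the product of the primes in $H_1$ at which the walk is degenerate, and let $g=\Nr\id g$. By Lemma \ref{Full},
$$\prod_v|I_v(\mathbf i)|\lle\min(1,gH_1^{-1/2}).$$
Modulo a prime dividing $\id g$, the walk is a connected graph with at most $k$ edges, hence with at most $k+1$ vertices. So at least $k-1$ of its $2k$ entries are congruent to an earlier entry. There are $\lle1$ choices for $\id g$ and for these patterns of congruences.

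Fix them. The $l$-th entry is then determined by the earlier ones modulo an ideal of norm $g_l\le g$, and $\prod_lg_l\ge g^{k-1}$. Put $\theta=\min(1,\log A/\log g)$, with $\theta=1$ if $g=1$. Then $\min(A,g_l)\ge g_l^\theta$, so the number of walks is
$$\ll\prod_l(1+A/g_l)\ll A^{2k}\min(A,g)^{1-k}.$$
Finally, $\min(A,g)^{1-k}\min(1,gH_1^{-1/2})\le A^{1-k}+H_1^{-1/2}$. This proves \eqref{Goal} in case (b).

\emph{Step 5: case} (c). Now $k=4$ and $\varsigma\le\rho$. Suppose that $\Delta(\mathbf a)=0$. Square roots of elements in distinct classes of $F^\times/F^{\times2}$ are linearly independent over $F$. So every class represented among the eight numbers $a_e$ is represented at least twice.

Write $a\id o=\id s\id t^2$ with $\id s$ squarefree. Elements in one class have the same $\id s$, and each $\id s$ arises from $\lle(A/\Nr\id s)^{1/2}$ elements $a$ of our box. A group of $l\ge2$ edges in one class can thus be chosen in $\lle\sum_{\id s}(A/\Nr\id s)^{l/2}\lle A^{l/2}$ ways. Including the initial vertex, there are $\lle A^5$ walks with $\Delta(\mathbf a)=0$. They contribute $\lle A^{-3}$ to $\mathcal E$.

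For the other walks, $\Delta(\mathbf a)$ is a nonzero algebraic integer, so $\prod_{v\in S}|\Delta(\mathbf a)|_v\ge1$. By Lemma \ref{Deep} there is an absolute $C\ge1$ such that
$$\varsigma\prod_v|I_v(\mathbf i)|\lle\min\Big(\rho,\ (NRA/\rho)^CH^{-\frac1{2n}}\Big)\le NRA\,H^{-\frac1{2n(C+1)}}.$$
This proves \eqref{Goal} in case (c), and with it the lemma.
\end{proof}

\section{Appendix}

\begin{lemma}\label{Amp}
There is a number $X_0\lle N$ such that
$$\sum_{\Nr\id l\le X}|\lambda_\pi(\id l)|\succcurlyeq X\qquad\text{for }X_0\le X\le Q^{O(1)}.$$
\end{lemma}

\begin{proof}
We have $\sum_{\id l}|\lambda_\pi(\id l)|^2(\Nr\id l)^{-s}=\zeta_F^S(s)L^S(s,\pi,\Ad)/\zeta_F^S(2s)$. The finite conductor of $\Ad\,\pi$ is at most $N^2$. The Euler factors at the finite places of $S$ cost $O(1)$ each, because $\vartheta<1/4$ \cite{BB}. Moreover $L(1,\pi,\Ad)\gg_\epsilon\Cond(\pi)^{-\epsilon}$, by \cite{HL} and \cite[Lemma 3]{BH10}.

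Insert a smooth cutoff, shift the contour to $\Re s=1/2+\epsilon$, and use the convexity bound. The residue is $\succcurlyeq X$ and the remainder is $\lle(XN)^{1/2}$. So $\sum_{\Nr\id l\le X}|\lambda_\pi(\id l)|^2\succcurlyeq X$ once $X\ge X_0$, for a suitable $X_0\lle N$.

Let $\alpha_{\id p}$ be a Satake parameter of largest modulus. Then $|\alpha_{\id p}|^4\ll1+|\lambda_{\Ad\pi}(\id p)|^2$. Using $\vartheta<1/4$ again, we get
$$\sum_{\id l}|\lambda_\pi(\id l)|^4(\Nr\id l)^{-1-\epsilon}\ll\big(\zeta_F(1+\epsilon)\,L^S(1+\epsilon,\Ad\,\pi\times\Ad\,\pi)\big)^{O(1)}\lle1.$$
When $\Ad\,\pi$ is cuspidal, the last step is Brumley's theorem \cite{Br} that Rankin--Selberg $L$-functions on $\GL_3\times\GL_3$ satisfy the standard convexity bound, including the bound $\Cond^\epsilon$ to the right of $1$. Otherwise $\pi$ is dihedral and $|\alpha_{\id p}|=1$. Hence the fourth moment up to $X$ is $\lle X$, and H\"older's inequality gives the lemma.
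\end{proof}

\end{document}
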